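\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\m}{\mathsf m}
\newcommand{\E}{\mathcal E}
\newcommand{\n}{\mathfrak n}
\newcommand{\f}{\mathfrak f}

\title{The hypoelliptic heat kernel at large time on amenable unimodular algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local limit theorem on all amenable unimodular real algebraic groups of exponential growth. For every left-invariant sub-Riemannian or Riemannian structure, the heat kernel satisfies
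$p_t(g)\sim C\,t^{\nu}(\log t)^{d}e^{-\kappa t^{1/3}}$ as $t\to\infty$.
The numbers $\kappa,\nu,d$ are given by a convex variational problem for the first Dirichlet eigenvalue of a polytope.

We then compute them in some cases, among which the three-dimensional group Sol. The exponent $\nu$ can vary continuously with the metric on a fixed group, and the logarithmic factor does occur.
\end{abstract}

\section{Introduction}

By H\"ormander's theorem, a left-invariant sub-Riemannian structure on a Lie group $G$ has a smooth heat kernel $p_t$. When $G$ is unimodular, Agrachev, Boscain, Gauthier and Rossi \cite{ABGR} showed that the intrinsic Laplacian is the sum of squares. For groups of type I they expressed $p_t$ as an integral of traces over the dual of $G$. This gives explicit formulas when the transformed Laplacian can be diagonalized, which seldom happens beyond low dimensions. In general one looks instead for the exact asymptotic behaviour of $p_t$.

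For $t\to\infty$, an asymptotic equivalent of $p_t$ is called a local limit theorem. Such theorems are known on groups of polynomial growth \cite{Al2}, on semisimple groups \cite{Bo} and on some non-unimodular solvable groups \cite{LP}; see \cite{BB} for the history. On an amenable unimodular group of exponential growth one has
\[
c\,e^{-Ct^{1/3}}\le p_t(e)\le C\,e^{-ct^{1/3}},\qquad t\ge1,
\]
by the work of Varopoulos, Alexopoulos and Hebisch \cite{VSC,Al1,He}; see also \cite{Va,CGP}. These bounds determine only the order of magnitude of $\log p_t(e)$. The closest exact result that we know in the literature is Revelle's equivalent $c_1n^{1/6}e^{-c_2n^{1/3}}$ for one random walk on the lamplighter group \cite{Re}.

In this paper we obtain the equivalent for every left-invariant structure on every amenable unimodular real algebraic group of exponential growth. It is (Theorem \ref{main})
\[
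p_t(g)\sim C\,t^{\nu}(\log t)^{d}\,e^{-\kappa t^{1/3}} .
\]
There is no restriction on the rank, on the step of the nilradical or on the distribution. For the examples of Section \ref{s-ex} the result reads as follows, where $\beta$ is a parameter of the metric.
\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
Group&$\kappa$&$\nu$&$d$\\\hline
Sol&$3(\pi^2/4)^{1/3}$&$1/6$&$0$\\\hline
$G_{10}$, $1<\beta<3$&$3(4\pi^2(1+\beta))^{1/3}$&$-\frac43-\frac{\beta-1}{\beta+1}$&$0$\\\hline
$G_{18}$, $\beta=1$&$3(32\pi^2)^{1/3}$&$-23/6$&$1$\\\hline
\end{tabular}
\end{center}

Our groups have the form $N\rtimes(K\times\R^r)$, with $N$ nilpotent and $K$ compact. A path that returns to the identity keeps its $\R^r$ component in a polytope of size $t^{1/3}$. We write $p_t(e)$ as an integral, over polytopes, of Plancherel traces on $N$. Two difficulties arise.
\begin{enumerate}
\item[i)] The traces must be bounded up to a constant factor, although the motions produced by different facets do not commute. We use H\"older's inequality for traces to reduce to paths that visit the facets repeatedly and in a prescribed order.
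\item[ii)] The path comes close to a facet only a bounded number of times, so these visits do not average out. We show that they converge to the jumps of a L\'evy process on a free nilpotent group.
\end{enumerate}

Several ideas come from earlier work. The confinement picture is that of Donsker and Varadhan \cite{DV}, and it underlies the bounds quoted above. The lifting to a free group is due to Rothschild and Stein \cite{RS}, and our function $\Phi$ is a volume in the sense of Nagel, Stein and Wainger \cite{NSW}. The use of H\"older's inequality imitates the chessboard estimates of \cite{FILS}. Other borrowings are indicated where they occur.

The paper is organized as follows. In Section \ref{s-pol} we describe the groups and solve the variational problem. In Section \ref{s-kill} we bound the heat semigroup killed outside a polytope and find its limit. In Section \ref{s-main} we prove the main theorem. Section \ref{s-ex} contains the examples.

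\section{The optimal polytope}\label{s-pol}

In this section we define $\kappa$, $\nu$ and $d$. Throughout the paper $c,C$ are positive constants that may change from line to line.

\subsection{Amenable unimodular algebraic groups}

We work under the following hypothesis.
\begin{description}
\item[(H)] $G=N\rtimes(K\times A)$ is unimodular, $N$ is a simply connected nilpotent Lie group, $K$ is a compact connected Lie group, and $A=\R^r$, $r\ge1$, acts faithfully on the Lie algebra $\n$ of $N$ by $\R$-diagonalizable automorphisms.
\end{description}

\begin{remark}
By the Levi decomposition, the identity component of an amenable real linear algebraic group has the form $N\rtimes(K\times A)$ with $A$ acting diagonalizably. The kernel of this action is a central factor, which can be included in $N$. Then $r=0$ if and only if the growth is polynomial. Hence (H) covers all the groups announced in the introduction.
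\end{remark}

Let $X_1,\dots,X_m$ be left-invariant fields that generate the Lie algebra of $G$, and let $p_t$ be the heat kernel of $\Delta_{sr}=\sum X_j^2$. We give $A$ the Euclidean structure whose Laplacian $\Delta$ is the projection of $\Delta_{sr}$. After an orthogonal change of frame, $X_j$ projects to $\partial_j$, with the convention $\partial_j=0$ for $j>r$.

Choose a $K\times A$-invariant complement $\mathfrak v$ of $[\n,\n]$ in $\n$, and a basis $(E_l)$ of $\mathfrak v$ made of weight vectors of $A$. The nonzero weights lie on the rays of distinct unit covectors $u_1,\dots,u_q$. Write the weight of $E_l$ as $c_lu_{i(l)}$ with $c_l>0$. If the weight is zero, put $i(l)=0$ and $c_l=1$.

\begin{definition}
Let $\mathbf e_0,\dots,\mathbf e_q$ be the standard basis of $\R^{1+q}$. The \textbf{degree} of $E_l$ is $c_l\mathbf e_{i(l)}$, and degrees add under brackets. To each basis of $\n$ made of iterated brackets of the $E_l$, associate the sum of the degrees of its elements. Let $\Gamma$ be the set of these sums, and
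\[
\Phi(h_0,h)=\max_{\gamma\in\Gamma}\gamma\cdot(h_0,h),\qquad (h_0,h)\in\R\times\R^q.
\]
\end{definition}

Such a basis contains every $E_l$, and $G$ is unimodular. Hence, for $\gamma\in\Gamma$,
\begin{equation}\label{gam}
\gamma_0\ge0,\qquad \gamma_1,\dots,\gamma_q\ge c,\qquad \textstyle\sum_{i\ge1}\gamma_iu_i=0 .
\end{equation}
The $u_i$ span $A^*$, so the polytopes
\[
\Om(h)=\{x\in A: u_i(x)<h_i,\ i=1,\dots,q\}
\]
are bounded. Put $z_i=h_i-u_i(x)$, so that $z=\min z_i$ is the distance to the boundary. Let $\lam(h)$ be the first Dirichlet eigenvalue of $-\Delta$ in $\Om(h)$, equal to $+\infty$ if $\Om(h)$ is empty. Let $\phi_h>0$ be the normalized eigenfunction. With $u=(u_1,\dots,u_q)$, the functions $\lam$ and $\Phi(h_0,\cdot)$ descend to $H=\R^q/u(A)$, on which we fix a norm $|\cdot|_H$. For $D\in\R$, $h+D$ means that $D$ is added to each coordinate.

We use the following standard facts about convex domains, locally uniformly in $h$. The function $\phi_h$ is Lipschitz, and the second eigenvalue is at least $(1+c)\lam(h)$. Moreover $\phi_h$ depends continuously on $h$ in $C^\infty$, in the interior and up to the open facets, where $\nabla\phi_h\ne0$. Finally $\nabla^2\log\phi_h\le-\pi^2/(\operatorname{diam}\Om(h))^2$, by \cite{AC}.

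\subsection{The variational problem}

\begin{proposition}\label{opt}
The function $\Phi(0,\cdot)+\lam$ is convex and has a unique minimum point $h^*$ in $H$. Each hyperplane $u_i=h_i^*$ carries a facet $\Sigma_i$ of $\Om(h^*)$. With $\phi_*=\phi_{h^*}$ and $a_i=\int_{\Sigma_i}|\nabla\phi_*|^2$,
\begin{equation}\label{exp}
\lam(h^*+y)=\lam(h^*)-a\cdot y+\sigma(y)+o(|y|_H^2),
\end{equation}
where $\sigma$ is continuous, positively homogeneous of degree two and positive on $H\setminus\{0\}$. Moreover $\Phi(0,h)\ge a\cdot h$ for all $h$, with equality at $h^*$.
\end{proposition}

\begin{proof}
\emph{Convexity.} We follow Colesanti \cite{Co}. Take two polytopes $\Om(h^0)$, $\Om(h^1)$. The Legendre transforms $v_0,v_1$ of $-\log\phi_{h^0},-\log\phi_{h^1}$ are smooth on $\R^r$. Their Hessians satisfy $\tr M_\iota(p)^{-1}=\lam(h^\iota)+|p|^2$. Let $-\log\varphi$ be the Legendre transform of $(v_0+v_1)/2$. The function $\varphi$ is defined on the Minkowski mean of the two polytopes, which is contained in $\Om(\frac{h^0+h^1}2)$. It tends to zero at the boundary and satisfies
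\[
-\Delta\varphi=\Big(\frac{\lam(h^0)+\lam(h^1)}2-\mathsf g\Big)\varphi,\qquad
\mathsf g=\frac{\tr M_0^{-1}+\tr M_1^{-1}}2-\tr\Big(\frac{M_0+M_1}2\Big)^{-1},
\]
where $\mathsf g$ is evaluated at $p=-\nabla\log\varphi$. Multiplying by $(\varphi-\eps)_+$, integrating and letting $\eps\to0$, we get
\begin{equation}\label{BM}
\frac{\lam(h^0)+\lam(h^1)}2-\lam\Big(\frac{h^0+h^1}2\Big)\ge\frac{\int\mathsf g\,\varphi^2}{\int\varphi^2}.
\end{equation}
We have $\mathsf g\ge0$, and $\mathsf g\ge c|M_0-M_1|^2$ on compact sets of positive matrices. In particular $\lam$ is convex.

\emph{The minimum.} If $\Om(h)\neq\emptyset$, a translation makes $h$ positive, and \eqref{gam} gives $\Phi(0,h)\ge c|h|_H$. Since $\lam\to\infty$ when the volume tends to zero, a minimum point $h^*$ exists. If the $i$-th hyperplane carried no facet, the set $\{z_i\le2\eps\}\cap\Om(h^*)$ would have volume $o(\eps)$. The test function $\phi_*\min(1,(z_i-\eps)_+/\eps)$ would then show that lowering $h_i^*$ by $\eps$ raises $\lam$ by $o(\eps)$. It lowers $\Phi$ by at least $c\eps$, a contradiction. For two minimum points, \eqref{BM} gives $M_0=M_1$. Their polytopes are thus translates of each other, and the points agree in $H$.

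\emph{The expansion.} Assume $h^*>0$. By scaling we may add multiples of $h^*$ to $y$, so let $y>0$. Let $\lam_\eps,\phi_\eps$ correspond to $h^*+\eps y$, normalized by $\int\phi_\eps\phi_*=1$. Green's formula in $\Om(h^*)$ gives
\begin{equation}\label{green}
\lam(h^*)-\lam_\eps=\sum_i\int_{\Sigma_i}\phi_\eps|\nabla\phi_*|.
\end{equation}
The boundary values of $\psi_\eps=(\phi_\eps-\phi_*)/\eps$ are bounded, and tend to $y_i|\nabla\phi_*|$ on the open facet $\Sigma_i$. Hence $(\lam(h^*)-\lam_\eps)/\eps\to a\cdot y$, and $(\Delta+\lam(h^*))\psi_\eps$ converges uniformly. Also $\psi_\eps\perp\phi_*$. Subtracting the harmonic extension of the boundary values, we see that $\psi_\eps$ is bounded and converges in $C^\infty_{loc}$. The limit $\psi$ equals $y_i|\nabla\phi_*|$ on the open facet $\Sigma_i$.

Let $x\in\Sigma_i$ be at distance $\varrho$ from the relative boundary of $\Sigma_i$ (put $\varrho=1$ if $r=1$). For $\varrho\ge C\eps$, consider $(\phi_\eps(\cdot+\eps y_iu_i)-\phi_*)/\eps$ in the half ball of radius $c\varrho$ at $x$. It is bounded, has bounded Laplacian, vanishes on the flat part and converges pointwise. So its gradient near $x$ converges and is $O(1/\varrho)$. Since $\nabla^2\phi_*=O(1/\varrho)$ there, Taylor's formula shows that
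\[
\eps^{-2}\big(\phi_\eps(x)-\eps y_i|\nabla\phi_*(x)|\big)
\]
converges and is $O(1/\varrho)$. The same bound is trivial for $\varrho<C\eps$. At each face of codimension two the polytope lies in a wedge of angle less than $\pi$, and a barrier gives $|\nabla\phi_*(x)|\le C\varrho^{c}$. Dominated convergence in \eqref{green} now gives \eqref{exp} along rays. Pointwise convergence of convex functions is locally uniform, so \eqref{exp} holds with $\sigma\ge0$ continuous.

\emph{Positivity.} Suppose $\sigma(y)=0$, and apply \eqref{BM} to $h^*$ and $h^*+\eps y$. The left side is $o(\eps^2)$. In $C^2_{loc}$ we have $v_1=v_0+\eps(\psi/\phi_*)\circ\nabla v_0+o(\eps)$. Thus $(\psi/\phi_*)\circ\nabla v_0$ is affine, that is, $\psi+\xi\cdot\nabla\phi_*$ is a multiple of $\phi_*$ for some $\xi\in A$. The boundary values give $y=u(\xi)$.

Finally, by minimality, $a$ is a subgradient at $h^*$ of the homogeneous convex function $\Phi(0,\cdot)$. This is the last assertion.
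\end{proof}

\begin{definition}\label{numbers}
For $\iota=0,1$, let $\mathcal C_\iota\subset H$ be the set of minimum points of the nonnegative piecewise linear function $\Phi(\iota,h)-a\cdot h$. Let $a_0$ be the minimum value for $\iota=1$. We set
\[
\kappa=\Phi(0,h^*)+\lam(h^*),\qquad \nu=\frac{\dim\mathcal C_0}6-\frac{a_0}2,\qquad d=\dim\mathcal C_1-\dim\mathcal C_0 .
\]
\end{definition}

Notice that $h^*\in\mathcal C_0$, and that $\mathcal C_0$ is the recession cone of the polyhedron $\mathcal C_1$.

\section{The killed heat semigroup}\label{s-kill}

In this section we study the diffusion killed when its $A$ component leaves $\Om(h)$. From now on $t$ is large and
\[
L=t^{1/3},\qquad h_0=\tfrac12\log t,\qquad s=t/n,
\]
where the integer $n$ is fixed in Proposition \ref{upper}. We call $h$ \textbf{good} if $|h/L-h^*|_H\le\eps_0$. Here $\eps_0$ is so small that $\lam(h^*+y)-\lam(h^*)+a\cdot y$ is comparable to $|y|_H^2$ for $|y|_H\le2\eps_0$.

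\subsection{Lifting and traces}

Let $\f$ be the free nilpotent Lie algebra over $\mathfrak v$ with the step of $\n$, and let $\pi:\f\to\n$ be the projection. We identify $\f$ with its group $F$. It is graded by the degrees. Let $\delta_{(h_0,h)}$ be the automorphism that multiplies the part of degree $\gamma$ by $e^{\gamma\cdot(h_0,h)}$. The group $K\times A$ acts on $F$: the element $x\in A$ acts by $\delta_{(0,u(x))}$, and $K$ preserves the grading. Fix a $K$-invariant scalar product for which the grading is orthogonal. Let $|f|$ be the left-invariant Riemannian distance from $e$ to $f$, and let $\rho$ be the right regular representation of $F$.

Lift the $X_j$ to left-invariant fields on $\tilde G=F\rtimes(K\times A)$. They generate its Lie algebra, because they do so modulo $[\f,\f]$. Write the points of $\tilde G$ as $(f,b)$ with $b=(k,x)$, and use the right Haar measure $df\,db$, where $K$ has mass one. Let $P^h_\tau$ be the semigroup of $\sum X_j^2$ killed outside $\{x\in\Om(h)\}$, and put
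\[
U_h=\sum_{\epsilon\in\{0,1\}^q}(-1)^{\epsilon_1+\dots+\epsilon_q}P_s^{h-\epsilon}.
\]
This self-adjoint operator has a nonnegative kernel. It counts the paths with $h_i-1\le\max_{[0,s]}u_i(x)<h_i$ for every $i$.

These operators have the form
\[
T\psi(f,b)=\iint T(b,b';f')\,\psi(ff',b')\,df'\,db'.
\]
Pushing $f'$ forward by $\pi$ gives the corresponding operators on $G$. Put $\Theta_T(f)=\int T(b,b;f)\,db$ and $\Tr_FT=\Theta_T(e)$, and define $\Tr_N$ in the same way on $G$. These are the traces given by the Plancherel formulas of $F$ and $N$. They are cyclic. The associated Schatten norms $\|\cdot\|_{F,p}$ and $\|\cdot\|_{N,p}$ satisfy H\"older's inequality and Fatou's lemma \cite{FK}. The $U_h$ have bounded integrable kernels, hence finite $2$-norm. So for a product $T$ of at least two of them, $\Theta_T(f)=\Tr_F(T\rho(f)^{-1})$ is continuous.

We say that we work \textbf{at scale $h$} when $\delta_{(h_0,h)}^{-1}$ is applied to the variable $f$. Then
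\[
X_j=\partial_j+Z_j+Y_j(b),\qquad Y_j(b)=k\cdot\delta_{(h_0,z_1,\dots,z_q)}^{-1}Y_j ,
\]
where $Z_j$ is left-invariant on $K$ and $Y_j\in\f$ is fixed. The pullback of the volume form of $\n$ by $\pi\circ\delta_{(h_0,h)}$ is
\[
\omega=\sum_{\gamma\in\Gamma}e^{\gamma\cdot(h_0,h)}\omega_\gamma ,
\]
with $\omega_\gamma$ nonzero and mutually orthogonal. If $\Theta_T$ is computed at scale $h$ and decays exponentially in $|f|$, then
\begin{equation}\label{push}
\Tr_NT=\frac1{|\omega|}\int_{\ker\omega}\Theta_T,\qquad c\,e^{\Phi(h_0,h)}\le|\omega|\le Ce^{\Phi(h_0,h)} .
\end{equation}

We regard a function $\psi$ on $\tilde G$ as a function of $b$ with values in $L^2(F)$. Put $|X\psi|^2(b)=\sum_j\|X_j\psi(b)\|^2$, and let $|\psi|(x)$ be the norm of $\psi$ in $L^2(F\times K)$. Since $Z_j+Y_j(b)$ is skew-symmetric,
\begin{equation}\label{dia}
\big|\nabla|\psi|\big|^2\le\int_K|X\psi|^2dk .
\end{equation}
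On $\Om(h)$ we have $\sum|Y_j(b)|^2\le CV$, where $V=t^{-1}+e^{-cz}$.

\begin{lemma}
Let $h$ be at bounded distance from a good point, and let $d\m=\phi_h^2\,db$. If $g\phi_h\in H^1_0(\Om(h))$ and $\bar g=\int g\,d\m$, then
\begin{equation}\label{hardy}
\int\frac{(g-\bar g)^2}{z^2}\,d\m\le C\int|\nabla g|^2d\m,\qquad
\int Vg^2d\m\le C\int\Big(\frac{g^2}t+|\nabla g|^2\Big)d\m .
\end{equation}
\end{lemma}

\begin{proof}
The function $\varphi=(g-\bar g)\phi_h$ is orthogonal to $\phi_h$. Hardy's inequality in convex domains and the spectral gap give
\[
\int\frac{\varphi^2}{z^2}\le4\int|\nabla\varphi|^2\le C\int\big(|\nabla\varphi|^2-\lam(h)\varphi^2\big)=C\int|\nabla g|^2d\m .
\]
For the second inequality, $V\le Cz^{-2}$ takes care of $g-\bar g$. By scaling $t\phi_h^2\le CL^{1-r}z^2$, so $\int V d\m\le C/t$, which takes care of $\bar g$.
\end{proof}

\subsection{An upper bound}

We write $h\vee h'$ for the coordinatewise maximum.

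\begin{proposition}\label{upper}
There is a multiple $n$ of $16$, depending only on $F$, with the following properties.
\begin{enumerate}
\item[i)] Let $h,h'$ be good, $D\ge0$ and $\theta\in\{\frac12,1\}$. Let $T$ be a product of $\theta n/4$ blocks of the form $U_{h+w^1}U_{h+w^2}U_{h'+w^3}U_{h'+w^4}$, where $|w^\alpha|_\infty\le D$ and the $w^\alpha$ may depend on the block. At scale $h\vee h'$,
\[
\Theta_T(f)\le C_D\,e^{-c_D|f|}\,e^{-\theta t(\lam(h)+\lam(h'))/2}.
\]
\item[ii)] For every $h$, $\ \Tr_NU_h^n\le Ct^C(1+|h|_H)^re^{-\Phi(0,h)-(t-1)\lam(h+1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove i), with constants depending on $D$, and then indicate the changes for ii).

\emph{Step 1: tails.} For a nonnegative kernel $W$, put $W^\eta(b,b')=\int e^{\eta|f|}W(b,b';f)\,df$. We claim that for small $\eta$, in operator norm on $L^2(db)$,
\begin{equation}\label{tail}
\|(P_\tau^{h+w})^\eta\|\le Ce^{C\tau/t}e^{-\tau\lam(h)},\qquad |w|_\infty\le D .
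\end{equation}
We use Davies' method \cite{Da}. Let $\varphi=-2\eta\min(|f|,R)$. By \eqref{dia} and \eqref{hardy}, the form
\[
\int|X\psi|^2db-\iint\sum_j(X_j\varphi)^2\psi^2\,df\,db
\]
is bounded below by $\lam(h+w)-C/t\ge\lam(h)-C'/t$ when $\eta$ is small. Hence $\|e^{\varphi}P_\tau^{h+w}e^{-\varphi}\|\le e^{C\tau/t-\tau\lam(h)}$. Apply this to functions of $b$ multiplied by the indicators of $\{|f|\le1\}$ and of $\{R-2\le|f|\le R+2\}$. As $F$ has polynomial growth, the kernel integrated over $R-1\le|f|\le R+1$ has norm at most $C(1+R)^Ce^{-2\eta R}e^{C\tau/t-\tau\lam(h)}$. Summing over $R\in\mathbb N$ proves \eqref{tail}. The same holds for $h'$.

\emph{Step 2: inserting a jump.} Fix a block and a generator $E_l$. Suppose first that $i=i(l)\ge1$ and $h_i\ge h_i'$; if $h_i<h_i'$, use the last two factors instead of the first two. A path $(g_\tau)$ counted by the first factor reaches
\[
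\{x\in\overline{\Om(h+D)}: u_i(x)\ge h_i-D-1\}
\]
for the first time at some $\varsigma\le s$. Let $\mathcal O=\{|x|<1\}\subset\tilde G$. For $\psi\ge0$, the function $v(\tau,\cdot)=P_\tau^{h+D+1}\psi$ solves the heat equation in $g_\varsigma\mathcal O$. The parabolic Harnack inequality \cite[Chapter III]{VSC} and left-invariance give
\[
v(2s-\varsigma,g_\varsigma)\le C\,v\big(2s+1-\varsigma,\;g_\varsigma\exp(\xi\,k_\varsigma^{-1}\cdot E_l)\big),\qquad|\xi|\le1 .
\]
By the strong Markov property, the product of the first two factors is at most $C$ times the transition operator of the following process. It is the diffusion run for time $2s+1$, killed outside $\Om(h+D+1)$ and also if $\varsigma>s$, with this jump inserted at time $\varsigma$. The variable $\xi$ is uniform on $[-1,1]$. At scale $h\vee h'$, the jump leaves $b$ fixed and multiplies $f$ on the right by $\exp(\beta\xi E_l)$, with $\beta\ge c$. The other two factors are dominated by the killed semigroup.

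\emph{Step 3: generators of weight zero.} If $i(l)=0$, Step 2 applies to the first two factors with $\varsigma=0$, but gives only $\beta=t^{-1/2}$. We extract a better variable.

Let $q_1$ be the density at time one of the diffusion started at $e$ and killed outside $\mathcal O$. For a unit vector $E\in\f$ and $g$ in a small ball $\mathcal B$ around $e$, the point $\exp(\xi E)g$ is joined to $e$ by a horizontal curve of length $C(1+|\xi|)$ in $\{|x|\le1/2\}$. Chaining the local scale-invariant Harnack inequality \cite[Chapter V]{VSC} along it gives $q_1(\exp(\xi E)g)\ge ce^{-C\xi^2}$. So for a small fixed $\epsilon$, $q_1$ dominates $c$ times the law of $\exp(\epsilon\xi E)g$, where $\xi$ is standard Gaussian and $g$ is independent and uniform in $\mathcal B$.

Thus each unit step of the diffusion can be marked, independently and with probability $c$, so that a marked step moves $x$ by less than one and has such an increment. We take $E$ proportional to $k^{-1}\cdot E_l$, where $k$ is the current $K$ component. In the first two factors, weaken the killing: require $x\in\Om(h+D+1)$ at integer times only, and $x\in\Om(h+D+2)$ at all times. Survival then does not depend on the Gaussian variables. If there are $J$ marks, let $\xi$ be the sum of these variables divided by $\sqrt J$. It is independent of their deviations from their mean. It enters through factors $\exp(\beta'\xi E_l)$ whose coefficients add up to $\beta=c\sqrt{J/t}$.

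Outside an event of probability $e^{-ct}$ we have $J\ge ct$, and hence $\beta\ge c$. On the exceptional event we use the jump at time zero.

\emph{Step 4: a bounded density.} Let $M=\dim F$. By Krener's theorem \cite{Kr}, there are $l_1,\dots,l_M$ such that the Jacobian of
\begin{equation}\label{kren}
\Psi(\xi)=\exp(\xi_1E_{l_1})\cdots\exp(\xi_ME_{l_M})
\end{equation}
is not identically zero. Assign these generators periodically to the blocks, and condition on everything except the one variable $\xi$ singled out in each block. The increment of $f$ over $M$ consecutive blocks is a polynomial map of $\xi\in\R^M$. By the Campbell--Hausdorff formula, its component along brackets of length $j$ has degree at most $j$. The part of degree $j$ is that of $\Psi(\beta_1\xi_1,\dots,\beta_M\xi_M)$. So its Jacobian $\mathcal J$ has bounded degree, and has a coefficient of size at least $c\min(1,\beta_1,\dots,\beta_M)^C$.

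We now argue as in \cite{RiS}. By B\'ezout's theorem, the number of regular preimages of a point is bounded. Hence the density $\mathsf p$ of the increment satisfies
\[
\int\mathsf p^{1+\epsilon}\le C\,\mathbb E|\mathcal J|^{-\epsilon}\le C\min(1,\beta_1,\dots,\beta_M)^{-C}
\]
for some $\epsilon>0$ depending only on $F$. The last bound follows from the inequality $\mathbb P(|\mathcal J|\le\alpha\|\mathcal J\|_{L^2})\le C\alpha^{1/\deg\mathcal J}$ for log-concave laws \cite{CW}. By Young's inequality, a product of $n_1$ independent such increments has a bounded density, where $n_1$ depends only on $\epsilon$. Set $n=16n_1M$.

\emph{Step 5: conclusion.} Write $T=W_1W_2$ with two halves of equal length, and put $\Lambda=\theta t(\lam(h)+\lam(h'))/4$. By Steps 2--4, $W_\iota(b,b';f)\le C\mathcal K_\iota(b,b')$. Here $\mathcal K_\iota$ is a product of Dirichlet heat kernels on $K\times\Om(h+D+2)$ and $K\times\Om(h'+D+2)$, plus a term for the exceptional events. That term is the constant $t^Ce^{-ct}$ on the product of these two sets.

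On $K\times\Om$, the Dirichlet semigroup has norm $e^{-\tau\lam(\Om)}$, and trace at most $C|\Om|\tau^{-r/2}$ for $\tau\ge1$. Use the trace bound for the first $L^2$ units of time and the norm bound for the rest. Since $\Lambda=O(L)$, the trace norm of $\mathcal K_\iota$ is at most $Ce^{-\Lambda}$. By \eqref{tail}, $\|W_\iota^\eta\|\le Ce^{-\Lambda}$. One of the two halves has an increment of size at least $|f|/2$, so
\[
\Theta_T(f)\le Ce^{-\eta|f|/2}\big(\tr\mathcal K_1W_2^\eta+\tr W_1^\eta\mathcal K_2\big)\le Ce^{-\eta|f|/2}e^{-2\Lambda}.
\]

For ii), take $h'=h$ and $D=0$. In Step 1 use only $V\le C$, with $\eta=t^{-1/2}$. In Step 3 use only the jump at time zero. In Step 5 use the trace bound for one unit of time. The losses are a power of $t$ and the volume of the polytope, and \eqref{push} concludes the proof.
\end{proof}

\subsection{The limit of the semigroup}

In this subsection $t\to\infty$ and $h/L\to h^*$, and we work at scale $h$. Let $T_\theta=e^{\theta t\lam(h)}\phi_h^{-1}P^h_{\theta t}\,\phi_h$. It acts on $L^2(df\,d\m)$, whose norm we write $\|\cdot\|_\m$. It is the Markov semigroup of the form
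\[
\E(\psi)=t\int|X\psi|^2d\m .
\]
Let $\Pi\psi=\int\psi\,d\m$, and let $\bar\psi$ be the average of $\psi$ over $K$.

Near the $i$-th facet we use the coordinates $x=Ly+(h_i-Lh_i^*-z_i)u_i$, with $y\in\Sigma_i$. For bounded $z_i$, and $y$ in a compact part of the open facet,
\begin{equation}\label{layer}
t\,\phi_h^2\,dx=(1+o(1))\,|\nabla\phi_*(y)|^2z_i^2\,dy\,dz_i .
\end{equation}

We also need a local Poincar\'e inequality. Let $\osc\psi(b)$ be the supremum of $\|\psi(\cdot\,g)(b)-\psi(b)\|$ over $g$ in the unit ball of $F\subset\tilde G$. There is $R_0$ such that, for $S\subset A$ with $R_0$-neighbourhood $S^+$,
\begin{equation}\label{poin}
\int_{K\times S}\big((\osc\psi)^2+\|\psi-\bar\psi\|^2\big)db\le C\int_{K\times S^+}|X\psi|^2db .
\end{equation}
Indeed, for each $g$ in a compact subset of $\tilde G$, integration along a horizontal curve gives this bound for $\psi(\cdot\,g)-\psi$. It remains to average in $g$. For the oscillation, note that $g\mapsto\|\psi(\cdot\,g)(b)-\psi(b)\|$ is subadditive on $F$. So its supremum on the unit ball is at most $C$ times its mean on the ball of radius two.

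\begin{lemma}\label{comp}
For every $\eps>0$ there is a neighbourhood $\mathcal W$ of $e$ in $F$ such that, for large $t$, $\E(\psi)+\|\psi\|_\m^2\le1$ implies
\[
\sup_{f\in\mathcal W}\|\rho(f)\psi-\psi\|_\m\le\eps,\qquad\|\psi-\Pi\psi\|_\m\le\eps .
\]
\end{lemma}

\begin{proof}
We may take $\psi$ smooth with compact support. By \eqref{dia} and \eqref{hardy}, $|\psi|$ is within $CL^{-1/2}$ of a constant in $L^2(\m)$. We can therefore choose a compact convex $S\subset\Om(h^*)$ such that $\psi$ has arbitrarily small norm outside $K\times LS$. Constants now depend on $S$.

Fix a large $R$ and a generator $E_l$ with $i=i(l)\ge1$. Choose $b=(k,x)$ uniformly in $K\times LS$. Choose $x'$ uniformly with $R\le z_i\le2R$ and $y$ in a fixed small disc of the open facet $\Sigma_i$. Lift the segment $[x,x']$ to a horizontal curve from $(e,b)$ to a point $(g,b')$, using $X_1,\dots,X_r$. The integral of $V^{1/2}$ along the segment is bounded, so $|g|\le C$. By the Cauchy--Schwarz inequality,
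\[
\|\psi(b)-\rho(g)\psi(b')\|^2\le\frac CR\int_{[x,x']}|X\psi|^2z_i^2 .
\]
The mean of the length measures of these segments has density at most $CL^{1-r}$. To see this, vary $x$ on the half near $x$, and vary $y$ and the parameter on the other half. On the segments, $t\phi_h^2\ge cL^{1-r}z_i^2$. So the mean of the left side is at most $C/R$. By \eqref{layer} and \eqref{poin}, the mean of $(\osc\psi(b'))^2$ is at most $C/R^3$.

For $|\xi|\le\xi_0=ce^{-CR}$, the element $\exp(\xi E_l)$ moves $\psi(b')$ by at most $\osc\psi(b')$. Choosing $x'$ well for each $b$ and putting $E_l'(b)=\mathrm{Ad}_gE_l$, we obtain
\begin{equation}\label{inv}
\int_{K\times LS}\sup_{|\xi|\le\xi_0}\big\|\rho(\exp\xi E_l'(b))\psi(b)-\psi(b)\big\|^2d\m\le\frac CR .
\end{equation}
If $i(l)=0$, then $\exp(\xi E_l)$ moves $\psi(b)$ by at most $C(1+|\xi|\sqrt t)\osc\psi(b)$. So \eqref{poin} gives \eqref{inv} with $E_l'=E_l$, for large $t$.

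With $\Psi$ as in \eqref{kren}, the products $\Psi(\xi)\Psi(\xi')^{-1}$ with $|\xi|_\infty,|\xi'|_\infty\le\xi_0$ cover a neighbourhood of $e$. The automorphisms $E_l\mapsto E_l'(b)$ of $F$ lie in a compact set. Hence the images of this neighbourhood contain a fixed neighbourhood $\mathcal W$. Each product has $2M$ factors, so the first assertion follows by taking $R$ large.

Let $\chi$ be a smooth probability density with compact support in $\mathcal W$. Then
\[
\partial_j\rho(\chi)\bar\psi=\int_K\rho(\chi)\big(X_j-Y_j(b)\big)\psi\,dk,\qquad\|\rho(\chi)Y_j(b)\|^2\le C_\chi V .
\]
By \eqref{dia} and \eqref{hardy}, this derivative has norm $O(t^{-1/2})$. So $\rho(\chi)\bar\psi$ is within $O(L^{-1/2})$ of the range of $\Pi$. It is close to $\psi$ by \eqref{poin} and the first assertion. This proves the second assertion.
\end{proof}

\begin{proposition}\label{lim}
There is a continuous convolution semigroup $(\mu_\theta)$ of symmetric probability measures on $F$, independent of the way in which $h/L\to h^*$, such that $\|T_\theta-\rho(\mu_\theta)\Pi\|\to0$ for every $\theta>0$. Moreover $\rho(\mu_\theta)$ is a norm limit of operators $\rho(\chi*\mu_\theta)$ with $\chi\in C_c^\infty(F)$.
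\end{proposition}

\begin{proof}
\emph{Step 1: subsequences.} Write $\Pi T_\theta\Pi=\rho(\mu^t_\theta)\Pi$. The symmetric probability measures $\mu_\theta^t$ are tight, by \eqref{tail}. Along a subsequence they converge weakly for all rational $\theta$, and then $\chi*\mu^t_\theta$ converges in $L^1$. Since $\E(T_\theta\psi)\le\|\psi\|_\m^2/\theta$, Lemma \ref{comp} shows that $\|T_\theta-\Pi T_\theta\Pi\|\to0$. It also shows that $\limsup\|T_\theta-\rho(\chi)T_\theta\|$ is arbitrarily small for suitable $\chi$. This gives the norm convergence and the last assertion.

Both extend to all $\theta>0$, since $\|\partial_\theta T_\theta\|\le1/\theta$. The limit is a semigroup. It is continuous at zero because, for $v\in C_c^\infty(F)$, we have $\langle v-T_\theta v,v\rangle\le\theta\E(v)\le C_v\theta$.

By Hunt's theorem \cite{Hu}, the semigroup is determined by the values of its Dirichlet form $\E_\mu$ on $C_c^\infty(F)$. It remains to compute these values independently of the subsequence.

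\emph{Step 2: the candidate.} Let $Y_j^0$ be the component of $Y_j$ along the generators of weight zero. For $i\ge1$, let $Y_j^i$ be its component in the subalgebra generated by the $E_l$ with $i(l)=i$. On $F\times K\times(0,\infty)$ put
\[
X_j^i=-u_i(\partial_j)\,\partial_z+Z_j+k\cdot\delta_{-z\mathbf e_i}Y_j^i .
\]
For $v\in C_c^\infty(F)$, with norms taken in $L^2(F\times K)$, define
\[
Q_i(v)=\inf_{\varphi_i}\int_0^\infty\sum_j\|X_j^i(v+\varphi_i)\|^2z^2dz,\qquad
Q_0(v)=\inf_{\varphi_0,\xi}\sum_j\|\xi_j+Z_j\varphi_0+(k\cdot Y_j^0)v\|^2 .
\]
Here $\varphi_i\in C_c^\infty(F\times K\times(0,\infty))$, $\varphi_0\in C_c^\infty(F\times K)$ and $\xi_j\in C_c^\infty(F)$, with $\xi_j=0$ for $j>r$. Put $Q=Q_0+\sum_{i\ge1}a_iQ_i$. We show that $\E_\mu(v)=Q(v)$.

\emph{Step 3: upper bound.} Given $\varphi_0,\varphi_i,\xi_j$, let
\[
\psi_t=v+t^{-1/2}\Big(\varphi_0+\sum_{j\le r}x_j\xi_j\Big)+\sum_{i\ge1}\varphi_i(z_i).
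\]
Since $|x|\le CL=o(\sqrt t)$, we have $\|\psi_t-v\|_\m\to0$. Moreover
\[
X_j\psi_t=t^{-1/2}\big(\xi_j+Z_j\varphi_0+(k\cdot Y_j^0)v\big)+\sum_{i\ge1}X_j^i(v+\varphi_i)(z_i)+\mathcal R_j ,
\]
where $\|\mathcal R_j\|\le CLt^{-1/2}V^{1/2}+C\sum_{i\ne i'}e^{-c(z_i+z_{i'})}$. Recall that $t\phi_h^2\le CL^{1-r}z^2$. It follows that the remainders and all cross terms contribute $o(1)$ to $\E(\psi_t)$. By \eqref{layer}, $\lim\E(\psi_t)$ can be made arbitrarily close to $Q(v)$.

\emph{Step 4: lower bound.} Let $\psi_t$ be smooth, with $\|\psi_t-v\|_\m\to0$ and $\E(\psi_t)\le C$. We show that $\liminf\E(\psi_t)\ge Q(v)$, passing to subsequences when needed.

For $i\ge1$, take a smooth $\zeta$ with compact support in the open facet $\Sigma_i$ and $0\le\zeta\le|\nabla\phi_*|^2$. Let $\langle\cdot\rangle$ be the normalized average in $y$ with weight $\zeta$. Apply \eqref{hardy} to $g=|\psi_t-v|$, whose mean tends to zero. With \eqref{layer}, this gives $\limsup\int_0^R\|\langle\psi_t\rangle-v\|^2dz\le C$, where $C$ does not depend on $R$. So $\langle\psi_t\rangle$ converges locally weakly to $v+\varphi$, with $\varphi\in L^2(df\,dk\,dz)$.

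Tangential derivatives fall on $\zeta$ with a factor $1/L$. Hence $\langle X_j\psi_t\rangle\to X_j^i(v+\varphi)$ as distributions. By Jensen's inequality, the part of $\E(\psi_t)$ in $\{y\in\operatorname{supp}\zeta,\ z_i\le R\}$ has lower limit at least
\[
\Big(\int\zeta\Big)\int_0^R\sum_j\|X_j^i(v+\varphi)\|^2z^2dz .
\]
For $R=\infty$ the last integral is at least $Q_i(v)$, because $\varphi$ can be approximated by test functions. Indeed, cutoffs $\chi$ near $z=0$ and $z=\infty$ with $|z\chi'|\le C$ produce vanishing errors, since $\varphi\in L^2$. So do slowly varying cutoffs in $f$. Friedrichs' mollification lemma then applies.

In the interior, take $\zeta\in C_c^\infty(\Om(h^*))$ with $0\le\zeta\le\phi_*^2$, and let $\langle\cdot\rangle$ be the normalized average with weight $\zeta(x/L)$. By \eqref{poin} and an integration by parts, $\sqrt t\langle\partial_j(\psi_t-\bar\psi_t)\rangle=O(1/L)$. Thus
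\[
\sqrt t\,\langle X_j\psi_t\rangle=\sqrt t\,\langle\partial_j\bar\psi_t\rangle+Z_j\sqrt t\,\langle\psi_t\rangle+(k\cdot Y_j^0)v+o(1),
\]
when tested against products of a function in $C_c^\infty(F)$ and a function in $L^2(K)$. The closure of the set of all $(\xi_j+Z_j\varphi_0)_j$ has the form $L^2(F)\otimes\mathcal S$, with $\mathcal S$ closed in $L^2(K)^m$. It contains the first two terms on the right. Testing against $C_c^\infty(F)\otimes\mathcal S^\perp$, we see that every weak limit of the left side has squared norm at least $Q_0(v)$. So this region contributes at least $(\int\zeta)Q_0(v)$.

The regions are disjoint for large $t$. Letting $R\to\infty$ and letting each $\zeta$ increase to its upper bound proves the claim.

\emph{Step 5: identification.} The spectral theorem gives
\[
\min_\psi\big(\E(\psi)+\alpha\|\psi-v\|_\m^2\big)=\alpha^2\int_0^\infty e^{-\alpha\theta}\langle v-T_\theta v,v\rangle\,d\theta .
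\]
As $t\to\infty$ and then $\alpha\to\infty$, the right side tends to $\E_\mu(v)$. Step 3 gives $\E_\mu(v)\le Q(v)$. Step 4, applied to almost minimizers with $\alpha\to\infty$ slowly, gives the opposite inequality.
\end{proof}

\begin{corollary}\label{conv}
Fix $w=(w^1,\dots,w^n)\in(\R^q)^n$, and let $T=U_{h+w^1}\cdots U_{h+w^n}$. At scale $h$, the function $e^{t\lam(h)}\Theta_T$ converges uniformly to a continuous function $\Theta_w\ge0$. For $w$ near zero, $\Theta_w(e)>0$.
\end{corollary}

\begin{proof}
Fix $y\in\R^q$. Since $\lam$ is convex and differentiable at $h^*$, we have $t(\lam(h)-\lam(h+y))\to a\cdot y$. Also $\|\phi_{h+y}-\phi_h\|_2\to0$. Let $\Pi_h$ be the orthogonal projection on $\phi_h$ in $L^2(db)$. By Proposition \ref{lim},
\[
e^{s\lam(h)}P_s^{h+y}-e^{a\cdot y/n}\rho\big((\delta_{(0,y)})_*\mu_{1/n}\big)\otimes\Pi_h\to0
\]
in norm. Hence $e^{s\lam(h)}U_{h+y}-B_y\otimes\Pi_h\to0$, where $B_y$ is convolution by a symmetric measure of mass $e^{a\cdot y/n}\prod_{i\ge1}(1-e^{-a_i/n})>0$. By the last assertion of Proposition \ref{lim}, $B_y$ is norm continuous in $y$.

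By Proposition \ref{upper} with $\theta=1/2$, the operators $e^{s\lam(h)}U_{h+y}$ are bounded in $\|\cdot\|_{F,n/2}$, locally uniformly in $y$. By Fatou's lemma so are the $B_y$. Since $\|W\|_{F,n}^2\le\|W\|\,\|W\|_{F,n/2}$, the convergence and the continuity hold in $\|\cdot\|_{F,n}$. H\"older's inequality gives uniform convergence to
\[
\Theta_w(f)=\Tr_F\big(B_{w^1}\cdots B_{w^n}\rho(f)^{-1}\big).
\]
This function is continuous in $w$ and $f$, and $\Theta_0(e)=\|B_0\|_{F,n}^n>0$.
\end{proof}

\section{Computation of the asymptotics}\label{s-main}

In this section we integrate over the polytopes. We write $d_{sr}$ for the sub-Riemannian distance.

\begin{theorem}\label{main}
Let $G$ satisfy {\rm (H)}, and let $p_t$ be the heat kernel of any left-invariant sub-Riemannian or Riemannian structure on $G$. Let $\kappa,\nu,d$ be as in Definition \ref{numbers}. There is $C_*\in(0,\infty)$ such that, as $t\to\infty$,
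\[
p_t(g)=(C_*+o(1))\;t^{\nu}(\log t)^{d}\,e^{-\kappa t^{1/3}},
\]
uniformly for $d_{sr}(e,g)=o(t^{1/3})$.
\end{theorem}

\begin{proof}
Put $\Lambda_t=L^{\dim\mathcal C_0/2}h_0^d\,e^{-\kappa L-a_0h_0}$, which equals $2^{-d}t^\nu(\log t)^de^{-\kappa t^{1/3}}$. Put also $S(h)=\Phi(h_0,h)+t\lam(h)$.

\emph{Step 1: a trace formula.} The integral $\int U_h\,dh$ is the heat semigroup at time $s$. So the kernel of $\int U_{h^1}\cdots U_{h^n}\,dh^1\cdots dh^n$ on $G$ equals $p_t(e)$ on the diagonal. Left translation by $x\in A$ preserves the Haar measure of $G$ and adds $u(x)$ to every $h^\alpha$. Integration over these common shifts therefore produces the trace. With the quotient measure on $H$,
\[
p_t(e)=\int_{H\times(\R^q)^{n-1}}\mathcal Z\,dh^1\cdots dh^n,\qquad\mathcal Z=\Tr_N(U_{h^1}\cdots U_{h^n})\ge0 .
\]
Here $H$ is identified with a complement of $u(A)$ containing $h^*$.

\emph{Step 2: polytopes that are not good.} We have $\mathcal Z\le\prod_\alpha\|U_{h^\alpha}\|_{N,n}$. Moreover $\mathcal Z=0$ unless consecutive polytopes meet. So the integration over their relative translations gives a factor polynomial in the $|h^\alpha|_H$. By Proposition \ref{upper} ii) and scaling,
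\[
\|U_h\|_{N,n}^n\le Ct^C(1+|h|_H)^r\exp\Big(-L\big(1-\tfrac1t\big)\big(\Phi(0,\cdot)+\lam\big)\big(\tfrac{h+1}L\big)\Big).
\]
By Proposition \ref{opt}, the value of $\Phi(0,\cdot)+\lam$ here is at least $\kappa$. It is at least $\kappa+c(1+|h|_H/L)$ if $h$ is not good. The region where some $h^\alpha$ is not good thus contributes $O(e^{-(\kappa+c)L})=o(\Lambda_t)$.

\emph{Step 3: polytopes far from each other.} By \eqref{gam},
\[
\Phi(h_0,h\vee h')\ge\tfrac12\Phi(h_0,h)+\tfrac12\Phi(h_0,h')+c|h-h'| .
\]
For good $h,h'$, Proposition \ref{upper} i) with $D=0$ and \eqref{push} then give
\[
\|U_hU_{h'}\|_{N,n/2}^{n/2}=\Tr_N(U_h^2U_{h'}^2)^{n/4}\le Ce^{-(S(h)+S(h'))/2-c|h-h'|}.
\]
Pair the cyclically ordered factors of $\mathcal Z$ in the two possible ways, apply H\"older's inequality to each pairing, and take the geometric mean. If all the $h^\alpha$ are good, we obtain
\[
\mathcal Z\le C\Big(\sum_\alpha e^{-S(h^\alpha)}\Big)\exp\Big(-c\sum_\alpha|h^\alpha-h^{\alpha+1}|\Big).
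\]
The part of this region where $\max_\alpha|h^\alpha-h^1|_\infty>D$ contributes at most $Ce^{-cD}\int_{\rm good}e^{-S}$, with $c,C$ independent of $D$.

\emph{Step 4: the main part.} It remains to consider $h^\alpha=h+w^\alpha$ with $h$ good, $w^1=0$ and $|w^\alpha|_\infty\le D$. There $\mathcal Z\le C_De^{-S(h)}$. Write $H=H_1\oplus H_2\oplus H_3$, where $H_1$ is the span of $\mathcal C_0$ and $H_1\oplus H_2$ is the direction of the affine span of $\mathcal C_1$. Fix $h^\circ$ in the relative interior of $\mathcal C_1$, and substitute
\[
h=Lh^*+\sqrt L\,y_1+h_0(h^\circ+y_2)+y_3,\qquad y_\iota\in H_\iota .
\]
The Jacobian is a constant times $L^{\dim\mathcal C_0/2}h_0^d$. We have $S(h)=\kappa L+a_0h_0+S_1+S_2$, where
\[
S_1=\Phi(h_0,h)-a\cdot h-a_0h_0,\qquad S_2=L\big(\lam(h/L)-\lam(h^*)+a\cdot(h/L-h^*)\big).
\]
A convex piecewise linear function grows at least linearly with the distance from its set of minimum points. Since $\mathcal C_1$ is the sum of $\mathcal C_0$ and a bounded set,
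\[
S_1\ge c\operatorname{dist}(h,h_0\mathcal C_1)\ge c(|y_2|+|y_3|)-C .
\]
By \eqref{exp}, $S_2\ge c|y_1|^2-C$ for good $h$, and $S_2\to\sigma(y_1)$ for fixed $y$. Hence $\int_{\rm good}e^{-S}\le C\Lambda_t$, and $e^{\kappa L+a_0h_0}\mathcal Z$ has an integrable majorant in $(y,w)$.

By \eqref{push},
\[
e^{\kappa L+a_0h_0}\mathcal Z=\frac{e^{-S_2}}{|\tilde\omega|}\int_{\ker\tilde\omega}e^{t\lam(h)}\Theta_T,\qquad
\tilde\omega=\sum_{\gamma\in\Gamma}e^{(\gamma-(a_0,a))\cdot(h_0,h)}\omega_\gamma ,
\]
with $T$ as in Corollary \ref{conv}. The norm $|\tilde\omega|$ is comparable to $e^{S_1}\ge1$. For fixed $y$, each exponent is a linear combination of $L$, $\sqrt L$, $h_0$ and $1$, so it is constant or tends to $\pm\infty$. There are thus two cases. Either $|\tilde\omega|\to\infty$, and the integrand tends to zero. Or $\tilde\omega$ has a nonzero limit $\omega_\infty$. In that case, by Corollary \ref{conv} and Proposition \ref{upper} i), the integrand tends to
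\[
e^{-\sigma(y_1)}|\omega_\infty|^{-1}\int_{\ker\omega_\infty}\Theta_w .
\]
The second case holds when $y_1\in\mathcal C_0$ and $h^\circ+y_2\in\mathcal C_1$, since then $S_1\le C|y_3|$. These conditions define a set of positive measure, on which the limit is positive for small $w$.

By dominated convergence, the main part is $(I_D+o(1))\Lambda_t$, where $I_D>0$ is finite and nondecreasing in $D$. By Steps 2 and 3, all limit points of $p_t(e)/\Lambda_t$ lie in $[I_D,I_D+Ce^{-cD}]$. Letting $D\to\infty$ proves the theorem for $g=e$.

\emph{Step 5: other points.} By symmetry and unimodularity,
\[
0\le p_t(e)-p_t(g)=\tfrac12\|p_{t/2}(\cdot\,g)-p_{t/2}\|_2^2\le\tfrac12d_{sr}(e,g)^2\sum_j\|X_jp_{t/2}\|_2^2 .
\]
The last sum equals $-\partial_tp_t(e)$. Since $\log p_t(e)$ is convex in $t$,
\[
-\partial_t\log p_t(e)\le\frac2t\log\frac{p_{t/2}(e)}{p_t(e)}=O(t^{-2/3}),
\]
and the proof is complete.
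\end{proof}

\begin{remark}
The constant $C_*$ is obtained as an integral involving $\mu_\theta$, and we have no closed form for it. The theorem does not treat non-amenable groups. Nor does it treat amenable Lie groups outside (H), such as $\R^4\rtimes\R$ with an action that has nontrivial Jordan blocks.
\end{remark}

\section{Explicit expressions on some solvable groups}\label{s-ex}

In this section we evaluate $\kappa$, $\nu$ and $d$. They depend on the sub-Riemannian structure only through its projection on $A$. Changing the length of $u_i$ only rescales $h_i$, so we need not normalize the $u_i$.

\subsection{The case of abelian $N$}

Here $\Gamma$ is a single point $\gamma$, and $\mathcal C_0=\mathcal C_1=H$. The optimal polytope solves $\int_{\Sigma_i}|\nabla\phi_*|^2=\gamma_i$, which is Jerison's Minkowski problem for the first eigenvalue \cite{Je}. If $\n_0$ is the zero weight space, then
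\[
\nu=\frac{q-r}6-\frac{\dim\n_0}2,\qquad d=0 .
\]

The first case is $\mathrm{Sol}=\R^2\rtimes\R$, a three-dimensional unimodular group that is not among the examples of \cite{ABGR}. Take
\[
\Delta_{sr}=\partial_x^2+(e^x\partial_y+e^{-x}\partial_z)^2 .
\]
The polytope is an interval of length $\ell$, and we minimize $\ell+\pi^2/\ell^2$. Hence
\[
p_t(g)\sim C_*\,t^{1/6}\exp\big(-3(\pi^2t/4)^{1/3}\big).
\]

\subsection{An exponent that depends on the metric}

Let $A=\R^2$. Give the strictly upper triangular $4\times4$ matrices the weights $x_1,0,-x_1$ on the generators $e_{12},e_{23},e_{34}$. Give the Heisenberg algebra the weights $x_2,-x_2$ on its generators. Let $\n$ be the sum of these two algebras with their centres identified, and let $G_{10}=N\rtimes A$. Take any structure whose Laplacian projects to $\beta\partial_1^2+\partial_2^2$.

The polytope is a rectangle with sides $\ell_1,\ell_2$. The centre of $\n$ is a bracket in two ways, so
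\[
\Phi=2\ell_1+\ell_2+3h_0+\max(\ell_1+h_0,\ell_2),\qquad\lam=\pi^2(\beta\ell_1^{-2}+\ell_2^{-2}).
\]
For $1<\beta<3$ the minimum lies on $\ell_1=\ell_2$, with
\[
a\cdot h=(2+\vartheta)\ell_1+(2-\vartheta)\ell_2,\qquad\vartheta=2\,\frac{\beta-1}{\beta+1}\in(0,1).
\]
Then $\mathcal C_0=\{\ell_2=\ell_1\}$, $\mathcal C_1=\{\ell_2=\ell_1+1\}$ and $a_0=3+\vartheta$. Therefore
\[
p_t(g)\sim C_*\,t^{-\frac43-\frac{\beta-1}{\beta+1}}\exp\big(-3(4\pi^2(1+\beta)t)^{1/3}\big).
\]

\subsection{A logarithmic factor}

Let $N'$ be a copy of the previous $N$ with $x_1$ and $x_2$ exchanged. Let $G_{18}=(N\times N')\rtimes A$ and $\beta=1$. By symmetry $a\cdot h=4\ell_1+4\ell_2$, and
\[
\Phi(h_0,h)-a\cdot h=6h_0+\max(h_0,\ell_1-\ell_2)+\max(h_0,\ell_2-\ell_1).
\]
So $\mathcal C_0$ is the line $\ell_1=\ell_2$, $\mathcal C_1$ is the strip $|\ell_1-\ell_2|\le1$, and $a_0=8$. We obtain
\[
p_t(g)\sim C_*\,t^{-23/6}\,\log t\;\exp\big(-3(32\pi^2t)^{1/3}\big).
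\]

\end{document}
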